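# Running a Quantum Circuit at the Speed of Data in Constant Area per Qubit

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Isailovic, Whitney, Patel and Kubiatowicz showed that ancilla factories can keep a circuit running at the speed of its data dependencies, for a fixed seven-qubit code. When the error must be made arbitrarily small, the best known schemes lose a logarithmic factor in area or time. We remove this factor for nearest-neighbor circuits in any fixed dimension and for standard arithmetic kernels, provided their width is at least cubic in the logarithm. The main component is a CCZ factory whose area per unit of bandwidth, counting all Clifford gates and error correction, is independent of the target error. We assume long-range physical gates and a noiseless controller with polynomial-size lookup tables.*

## 1 Introduction

A long quantum computation must keep its qubits encoded, and both quantum error correction (QEC) and non-Clifford gates consume ancillae. Isailovic et al. [1] asked what it costs to supply ancillae so quickly that only data dependencies limit execution. They called this running at the *speed of data*. Their factories took 66% to 93% of the area. Those figures are for one level of the [[7,1,3]] code, and thus for a fixed logical error rate.

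Later work studies how the cost grows as the error falls. For a circuit of width $W$ and depth $D$, with target error $\varepsilon\le 1/2$, put
$$\lambda=\log_2(WD/\varepsilon).$$
Constant area overhead was first reached with polynomial slowdown [2, 3]. Nguyen and Pattison reduced the slowdown to $\lambda^{1+o(1)}$ [4], and Han and Liu to $O(\lambda)$ [5].

Many Clifford operations have constant overhead when done in batches [6, 7], but non-Clifford gates remain a bottleneck. Distillation can use a constant number of raw states per output [8], though that count leaves out its Clifford circuit. Almost-constant factories are known [4, 10]. Good sparse codes with linearly many transversal CCZ gates now exist [9]. Their gates act on a special logical subspace, however, and the circuits used in [5] to load such a subspace take time proportional to its dimension.

We show that a broad class of universal circuits can be run with **$O(W+\lambda^3)$ physical qubits in $O(D)$ steps** (Theorem 10). To our knowledge, no earlier scheme for a universal class makes both overheads constant. For arbitrary circuits, the slowdown becomes $O(\log W)$, independent of $D$ and $\varepsilon$.

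The key observation concerns decoding. Unencoding a block spreads a few physical errors over many logical qubits, but the resulting pattern has low entropy. Sacrificing some of those qubits as tests identifies the pattern almost completely.

Section 2 builds the Clifford operations. Section 3 describes the class of circuits, and Section 4 constructs the CCZ factory. Section 5 assembles the architecture and compares it with earlier ones, and Section 6 concludes.

## 2 Ancilla Preparation Circuits

### 2.1 Computing on Encoded Words

We take two recent code constructions as given. A matrix is *sparse* if its row and column weights are bounded.

**Fact 1** (good quantum locally testable codes; [9, Theorem 1.1] and [5, Section 3.1], building on work of Gay and Jeronimo). *There is an infinite family of $[[n,k,d]]$ CSS codes with $k,d=\Omega(n)$ and sparse check matrices $H_X,H_Z$. For a constant $\kappa$ and either matrix $H$, each $\sigma$ in the image of $H$ equals $Hg$ for some $g$ with $|g|\le\kappa|\sigma|$. Successive lengths have bounded ratio.*

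**Fact 2** (good multiplication codes with local checks; [11], see also [12]). *There are a fixed finite field $K$ of characteristic two, constants $\rho,\eta>0$, and an infinite family of pairs of linear codes $A,C\subseteq K^m$ such that:*

- *each code is the kernel of a matrix of bounded row weight;*
- *$\dim A\ge\rho m$, and $C$ has distance at least $\eta m$;*
- *the coordinatewise product $\alpha*\beta$ lies in $C$ for all $\alpha,\beta\in A$;*
- *successive lengths have bounded ratio.*

We may take the matrices in Fact 2 to be sparse. Keep only independent rows, give each check its own copy of every coordinate it uses, and tie the copies together by chains of equality checks in both codes. This changes the parameters by constant factors.

Let $m$ be the least available length above a large constant times $\lambda$. Let $n$ be the least length with $k\ge 12m\log_2|K|$. Both are $\Theta(\lambda)$. We call a block of the quantum code a *word*, and its $k$ logical qubits its *lanes*.

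We use the usual standard form. Let $P$ index a column basis of $H_Z$. A vector in $\ker H_Z$ is determined by its entries outside $P$, so $H_X$ has a column basis $N$ disjoint from $P$. Let $I$ be the remaining $k$ positions. For each $i\in I$ there are vectors
$$\bar x_i\in\ker H_Z \text{ supported in } \{i\}\cup P,\qquad \bar z_i\in\ker H_X \text{ supported in } \{i\}\cup N,$$
both equal to 1 at $i$. These define the logical operators. Let $\Lambda_X$ and $\Lambda_Z$ have rows $\bar x_i$ and $\bar z_i$, respectively.

Three constant-depth operations recur below.

- **Project:** measure all checks, and cancel the outcomes with $X$ gates on $P$ and $Z$ gates on $N$. This commutes with every $X(\bar x_i)$ and $Z(\bar z_i)$.
- **Encode:** put the input on $I$, $|+\rangle$ on $P$ and $|0\rangle$ on $N$, then Project.
- **Unencode:** measure $P$ in the $X$ basis and $N$ in the $Z$ basis. Correct qubit $i$ according to the parities of the outcomes on $\bar x_i$ and $\bar z_i$.

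An error $X(e)$ just before Unencode becomes $X(\Lambda_Ze)$ on the output. Likewise $Z(e)$ becomes $Z(\Lambda_Xe)$.

### 2.2 Evaluation Methodology

Area is the number of physical qubits, and latency is the number of time steps. Gates act on at most three qubits, at any distance.

Noise is *local stochastic*. The set $\Phi$ of faulty locations, including idles and measurements, satisfies $\Pr[S\subseteq\Phi]\le p^{|S|}$ for every $S$. Faulty locations act arbitrarily.

Between steps, a noiseless controller makes a constant number of rounds of parallel table lookups, each on $O(n)$ bits. The tables have size $2^{O(n)}=\mathrm{poly}(WD/\varepsilon)$. Given the codes, exhaustive search fills them in polynomial time.

It suffices to study Pauli faults. For fixed $\Phi$, a *run* is a choice of Pauli faults on $\Phi$ together with a measurement record of nonzero amplitude. A run *succeeds* if, just before the final readout, its state is a linear combination of states $E|\bar\psi\rangle$. Here $|\bar\psi\rangle$ is the correct encoded state and $E$, which includes readout faults, has weight below $d/2$ on each word.

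If every run succeeds, then by linearity the real state has this form too, and the decoded output has exactly the right distribution. We therefore let an adversary choose the run as a function of $\Phi$, and bound the probability that the chosen run fails.

Call a probability *negligible* if it is $e^{-\Omega(n)}$. Call a random set $E$ *rare* if $\Pr[S\subseteq E]\le q^{|S|}$ for all $S$, where $q$ is independent of $n$ and tends to 0 with $p$. An error is rare if its support is. Throughout, $p$ is a sufficiently small constant and $n$ is sufficiently large. The next lemma is the standard cluster argument [2, 14].

**Lemma 1.** *Let $E$ be rare.*

*(a) Its union with another rare set is rare, as is its light cone in a constant-depth circuit.*

*(b) In a graph of bounded degree $\nu$, any union of disjoint connected sets, each having at least a fixed fraction $a>0$ of its vertices in $E$, is rare.*

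*(c) For fixed $\delta>0$, the probability that $E$ contains $\delta n$ of $O(n)$ given positions is negligible.*

*Proof.* For (a), if $S$ lies in the new set, then the old sets contain $|S|/c$ of at most $c|S|$ candidates, for a constant $c$. This has probability at most $2^{O(|S|)}q^{\Omega(|S|)}$. The same union bound gives (c).

For (b), suppose $S$ lies in the union. The connected sets that meet $S$ form a set of some size $u\ge|S|$. There are at most $2^{\nu u}$ candidates for it, since we can search outward from $S$ and record which neighbors of each visited vertex belong to it. The probability is therefore at most
$$\sum_{u\ge|S|}(2^{\nu+1}q^a)^u\le(2^{\nu+2}q^a)^{|S|}.\qquad\blacksquare$$

### 2.3 Encoded Ancillae and QEC

A noisy Project first rounds each measured syndrome to a nearest vector in the image of its check matrix. The use of local testability for state preparation is known; see [4] and the attribution to Pattison in [7].

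**Lemma 2.** *A noisy Project equals an ideal Project with the rounded outcomes, preceded and followed by rare errors.*

*Proof.* Push all faults to the end of the measurement circuit. They become a rare data error and a rare flip $f$ of the outcomes.

Consider $H=H_Z$. Let $\sigma$ be the true outcome, let $\hat\sigma$ be the rounding of $\sigma+f$, and let $g$ be a lightest solution of $Hg=\sigma+\hat\sigma$. The syndrome projectors satisfy $\Pi_\sigma=X(g)\Pi_{\hat\sigma}X(g)$, so it remains to show that $g$ is rare.

Join vertices of the Tanner graph at distance at most two. Take a component of $\operatorname{supp}g\cup\operatorname{supp}Hg$. It consists of the supports of some part $g'$ of $g$ and of $Hg'$. Minimality of $g$ and Fact 1 give $|g'|\le\kappa|Hg'|$.

The vector $\hat\sigma+Hg'$ was also available for rounding, so $f$ covers at least half of $\operatorname{supp}Hg'$. Thus $f$ covers at least a fraction $1/(2\kappa+2)$ of the component, and Lemma 1(b) applies. The case of $H_X$ is symmetric. ∎

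**Lemma 3.** *The following word operations take $O(n)$ qubits and $O(1)$ steps: preparing $|\bar0\rangle$ or $|\bar+\rangle$ in all lanes, transversal CX, any logical Pauli, and readout in the $X$ or $Z$ basis. Each fails with negligible probability and leaves a rare error, whose parameter does not grow with time.*

*Proof.* To prepare $|\bar0\rangle$, apply only the $X$-check half of Project to $|0\rangle^{\otimes n}$. The preceding error in Lemma 2 is then of $Z$ type and acts trivially. Preparation of $|\bar+\rangle$ is symmetric.

Readout measures every qubit and decodes to a nearest codeword. It is correct when fewer than $d/2$ outcomes are wrong, so Lemma 1(c) applies.

After each operation, including idling, we teleport the word through a fresh encoded Bell pair [15]. The Bell measurement consists of a CX and two readouts. The outgoing error depends only on faults in the last $O(1)$ steps. ∎

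### 2.4 Operations Between Lanes

A *tile* is $k$ words, and a *bank* is $k$ tiles. *Transposing* a tile exchanges lane $i$ of word $j$ with lane $j$ of word $i$. Our circuit is the batched code switch of Xu et al. [6]. We replace their global minimum-weight decoder by local decoders and an outer code, which keeps the tables polynomial.

**Lemma 4.** *All tiles of a bank can be transposed with $O(n^3)$ qubits in $O(1)$ steps, with negligible failure probability.*

*Proof.* **One tile.** Form an $n\times n$ array whose columns are words. The columns in $I$ hold the data, those in $P$ hold $|\bar+\rangle$, and those in $N$ hold $|\bar0\rangle$. Project every row, so that the rows become words. Then Unencode across the rows using word operations.

Initially $Z(\bar z_i\otimes\bar z_j)$ acts as $Z$ on lane $i$ of column $j$. It commutes with the row projections, and Unencode turns it into $Z$ on lane $j$ of row $i$. The same holds for $X(\bar x_i\otimes\bar x_j)$, so the ideal circuit transposes.

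By Lemma 2, we need only handle a rare error just before ideal row projections. Write its $X$ part as a matrix $e$; the $Z$ part is symmetric. It causes the logical error $\Lambda_Ze\Lambda_Z^T$.

For rows $h,h'$ of $H_Z$, the operator $Z(h\otimes h')$ is both a product of column stabilizers and a product of measured row checks. The outcomes therefore reveal $H_ZeH_Z^T$. Call its entries *detectors*. Join two sites of the array if they share a detector of either Pauli type. This graph has degree at most a constant $\nu\ge2$.

**Small undetected errors are harmless.** Suppose $H_ZyH_Z^T=0$ and $|y|<d$. Then $y$ occupies fewer than $d$ rows and fewer than $d$ columns. On any set of fewer than $d$ positions, $\bar z_i$ agrees with a vector in the row space of $H_Z$ (the cleaning lemma [16]). Substituting such vectors on both sides gives $\bar z_i^Ty\bar z_j=0$.

**Decoding.** Number the sites $1,2,\dots$ and give site $v$ weight $1+2^{-v}$, which breaks all ties. Let $\hat e$ be the lightest matrix with the observed detectors. Each component of $e+\hat e$ has zero detectors, so by minimality at least half of it lies in $e$. By Lemma 1, the union $E$ of the supports of $e$ and $\hat e$, over both Pauli types, is rare.

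Put $t=\lfloor\log_\nu n\rfloor-1<d$. Call the array *bad* if some connected set of at least $t$ sites has at least half its sites in $E$. If the array is not bad, each component of $e+\hat e$ has fewer than $t$ sites. The correction $\Lambda_Z\hat e\Lambda_Z^T$ is then right.

To compute $\hat e_v$, take the ball $B$ of radius $t$ about $v$, which has at most $n$ sites. Look up the lightest $y$ on $B$ that matches all detectors contained in $B$. We claim that $y_v=\hat e_v$ unless the array is bad.

Suppose they differ, and let $Y$ be the component of $v$ in $y+\hat e|_B$. Flipping $Y$ preserves the detectors inside $B$, so $y$ is lighter than $\hat e$ on $Y$. If $|Y|\le t$, every detector touching $Y$ lies inside $B$. Flipping $Y$ would then improve $\hat e$, which is impossible. So $|Y|>t$, at least half of $Y$ lies in $\hat e$, and the array is bad.

**The outer code.** By the count in Lemma 1, any $j$ specified arrays are all bad with probability at most $\beta^j$, where
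$$\beta=n^2\sum_{u\ge t}(2^{\nu+1}\sqrt q)^u\le 1/n$$
for a small enough constant $q$. Even a bad array outputs valid words with only a logical Pauli error.

Use word operations to Encode the $k$ tiles into $n$ tiles, position by position, and transpose each. Then measure the checks across tiles, correct each position, and Unencode. This fails only if at least $d/2$ arrays are bad, which has probability at most $2^nn^{-d/2}$, or if a word operation fails. ∎

**Corollary 5.** *Take $k^2$ groups of $O(1)$ words each. Any constant-depth circuit of CX gates and $X$- or $Z$-basis preparations and measurements on the lanes of a group can be applied to all groups at once. Pauli corrections may differ between groups. This takes $O(n^3)$ qubits and $O(1)$ steps, and fails with negligible probability.*

*Proof.* Put corresponding words of the groups in one bank and transpose. Each operation on lanes becomes a word operation. Transpose back afterward. ∎

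## 3 Circuit Characteristics

### 3.1 Shapes

Our circuits use $H$, $X$, $Z$, CX, CZ, CCZ and Toffoli gates. They start in $|0\rangle^{\otimes W}$ and end with a computational-basis measurement. This gate set is computationally universal, and we add the $\pi/8$ gate in Section 5.2.

Number the qubits $0,\dots,W-1$. Two gates have the same *shape* if they are of the same kind and the operands of one are a translate of the operands of the other. We measure a circuit by the largest number $s$ of shapes in any one layer. The shapes may change from layer to layer, and the positions at which they occur are arbitrary.

### 3.2 Benchmarks

Every nearest-neighbor circuit on a grid of fixed dimension has $s=O(1)$ when the grid is numbered row by row. The three kernels studied in [1] also have forms with $s=O(1)$.

**Ripple-carry adder.** Interleave the registers by bit position. Every gate then has bounded range.

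**Carry-lookahead adder** [17]. Interleave the registers, and store the level-$t$ propagate bit of block $j$ at bit position $2^tj+2^{t-1}$, for $t\ge1$. The gates of a level-$t$ round are translates of one another by multiples of $2^t$ positions. Only a bounded number of rounds overlap.

**Quantum Fourier transform.** Use the linear nearest-neighbor form [18], with rotations compiled into Clifford and $\pi/8$ gates.

## 4 The CCZ Factory

We describe each circuit for one group of $O(1)$ words and run it on $k^2$ groups through Corollary 5. An element of $K$ occupies $\log_2|K|$ lanes. With $\mathrm{Tr}:K\to\mathbb F_2$ the trace, define
$$Z(z)|x\rangle=(-1)^{\mathrm{Tr}(z\cdot x)}|x\rangle,\qquad U|a,b,c\rangle=(-1)^{\mathrm{Tr}(abc)}|a,b,c\rangle .$$
The gate $U$ is a fixed product of CCZ gates, and it is symmetric in its three arguments.

A constant-depth circuit on three registers $K^m$ is *$\gamma$-accurate* if, except with negligible probability, its run applies a linear combination of operators
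$$\big(Z(z_1)\otimes Z(z_2)\otimes Z(z_3)\big)\,U^{\otimes m},\qquad |z_j|\le\gamma m .$$
Register $j$ is *clean* if $z_j=0$ in every term.

### 4.1 Test Positions

The following is the Occam's razor bound of learning theory [19], applied to error patterns. Let $h_2$ be the binary entropy and put $\varphi(\delta)=3h_2(2\delta)+4\delta\log_2|K|$. This tends to 0 with $\delta$.

**Lemma 6.** *Fix $0<\delta\le1/4$. Let $G,G'$ be $\ell\times M$ matrices over $\mathbb F_2$ or $K$, with $\ell$ and $M$ large. Their row indices split into sets $T,T',L$, with $|L|\ge\ell/4$, such that the following holds. If $|z|,|\hat z|\le\delta M$ and $Gz,G\hat z$ agree on $T$, then $|G(z+\hat z)|\le\varphi(\delta)M$. The same is true for $G'$ and $T'$.*

*Proof.* Assign each index to one of the three sets uniformly at random. There are at most $V=2^{h_2(2\delta)M}|K|^{2\delta M}$ possible vectors $z+\hat z$. For large $M$ we have $\varphi(\delta)M\ge2\log_2(8V)$. An image of greater weight therefore avoids $T$ with probability at most $(4/9)^{\log_2(8V)}\le1/(8V)$.

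Each of $T$ and $T'$ thus fails with probability at most $1/8$. Also $|L|\ge\ell/4$ with probability tending to 1. ∎

### 4.2 A Simple, Noisy Factory

We apply $U$ to a bare copy of the data. Golowich and Guruswami [13] extract bare qubits with constant overhead from specially built codes, and Xu et al. [6] use faulty non-Clifford measurements with growing overhead. Test positions give constant overhead with our words.

**Lemma 7.** *For every $\gamma>0$, there is a $\gamma$-accurate circuit when $p$ is small enough.*

*Proof.* Apply Lemma 6 to $\Lambda_Z$ and $\Lambda_X$. Prepare an ancilla word with $|0\rangle$ in lanes $T\cup L$ and $|+\rangle$ in lanes $T'$. Copy the three registers into $L$ with CX gates. They fit, by our choice of $k$.

Unencode this word physically, then measure $T$ in the $Z$ basis and $T'$ in the $X$ basis. All faults so far amount to an error $X(e)Z(e')$ just before Unencode. Except with negligible probability, $|e|,|e'|\le\delta n$.

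The tests reveal $\Lambda_Ze$ on $T$ and $\Lambda_Xe'$ on $T'$. Look up lightest consistent vectors $\hat e,\hat e'$ and apply the corresponding corrections on $L$. By Lemma 6, at most $2\varphi(\delta)n$ bare qubits remain in error.

Apply $U$ physically to each bare triple and measure it in the $X$ basis. Apply $Z$ to each original qubit whose copy gave outcome 1. At most $\delta n$ further triples suffer faults, except with negligible probability.

Each triple multiplies the amplitude of the original basis state by a function of its own value $(a,b,c)$. For an undamaged triple this function is proportional to $(-1)^{\mathrm{Tr}(abc)}$. For a damaged triple it is arbitrary, and so equals that phase times a linear combination of $Z$ operators. Since $n=O(m)$, we can choose $\delta$ with $(2\varphi(\delta)+\delta)n\le\gamma m$. ∎

### 4.3 A Three-Stage Factory

We now clean one register per stage. Suppressing errors on one operand at a time appears in small Toffoli distillation circuits [20], and multiplication codes underlie [8]. With large sparse codes, the difficulty is that errors on the other two registers spread. Test positions contain them.

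**Lemma 8.** *Suppose there is a $\gamma$-accurate circuit with $\gamma<\min(\eta/2,1/4)$. Then there is a $\lceil4/\rho\rceil\varphi(\gamma)$-accurate circuit in which any one chosen register is clean and all previously clean registers remain clean.*

*Proof.* By symmetry, choose the third register. Let $J$ be an information set of $A$, and let $G$ be the generator matrix that is the identity on $J$. Apply Lemma 6 with $G'=G$ and $\delta=\gamma$. This gives $L\subseteq J$ with $|L|\ge\rho m/4$, and a test set inside $J\setminus L$. We first implement $U$ on inputs $a,b,c\in K^L$. Vectors on a subset of positions are extended by zeros.

Products of words of $A$ take every value on $L$, and they lie in $C$. Hence no nonzero $u\in C^\perp$ is supported in $L$. Each such $u$ is therefore determined by its entries outside $L$.

**Step 1: encode $a$ and $b$.** Put $a$ on $L$ and $|+\rangle$ elsewhere, and measure the checks of $A$. Cancel the syndrome with $X$ gates outside $J$, which is possible because $J$ is an information set. Up to normalization,
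$$|a\rangle\mapsto\sum_{\alpha\in A,\ \alpha|_L=a}|\alpha\rangle .$$
Do the same for $b$.

**Step 2: encode $c$.** Put $c$ on $L$ and $|0\rangle$ elsewhere. Measure $X(u)$ for $u$ in a sparse set spanning $C^\perp$ over $\mathbb F_2$. This gives $\sum_{u\in C^\perp}\chi(u)|c+u\rangle$ for a known character $\chi$. Since $u$ is determined outside $L$, we can cancel $\chi$ with $Z$ gates there.

**Step 3: apply the given circuit.** Because $\alpha*\beta\in C$, the ideal phase on $|\alpha,\beta,c+u\rangle$ has exponent
$$\mathrm{Tr}\big((\alpha*\beta)\cdot(c+u)\big)=\sum_{i\in L}\mathrm{Tr}(a_ib_ic_i),$$
as required. By linearity, we may consider one error term $(z_1,z_2,z_3)$.

**Step 4: decode $c$.** Repeat the measurements of Step 2. They reveal the coset $z_3+C$. Since $2\gamma<\eta$, this determines $z_3$, and we cancel it. Measure the positions outside $L$ in the $Z$ basis, deduce $u$, and subtract it on $L$. The third register is now clean.

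**Step 5: decode $a$ and $b$.** Measure the first register outside $L$ in the $X$ basis, with outcome $r$. Writing $\alpha=G^Ty$, the amplitude of $|a\rangle$ is multiplied by
$$\sum_{y\in K^J,\ y|_L=a}(-1)^{\mathrm{Tr}(y\cdot G(r+z_1))}.$$
This vanishes unless $Gr$ and $Gz_1$ agree on $J\setminus L$. When they agree, it is proportional to the phase of $Z\big(G(r+z_1)|_L\big)$.

Look up a lightest $\hat z$ such that $G\hat z$ agrees with $Gr$ on $J\setminus L$, and apply $Z\big(G(r+\hat z)|_L\big)$. The remaining error is $G(z_1+\hat z)|_L$. Since $|\hat z|\le|z_1|\le\gamma m$, Lemma 6 bounds its weight by $\varphi(\gamma)m$. If $z_1=0$ then $\hat z=0$, so a clean register stays clean. Treat the second register in the same way.

Steps 1, 2, 4 and 5 fall under Corollary 5. Running $\lceil4/\rho\rceil$ copies in parallel covers $m$ triples with the stated accuracy. ∎

**Theorem 9.** *Below a constant noise threshold, CCZ can be applied lane by lane to $k^2$ triples of words with $O(k^3)$ qubits in $O(1)$ steps, with negligible failure probability.*

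*Proof.* Put $\gamma_{j+1}=\lceil4/\rho\rceil\varphi(\gamma_j)$. Choose $\gamma_0$ so that $\gamma_0,\gamma_1,\gamma_2$ are all below $\min(\eta/2,1/4)$. Start from Lemma 7 and apply Lemma 8 once for each register. All three are then clean.

Fix $\theta\in K$ with $\mathrm{Tr}\,\theta=1$. On inputs $a,b\in\{0,1\}$ and $c\in\{0,\theta\}$, the gate $U$ is CCZ. CX gates perform and undo this embedding, and $\lceil k/m\rceil=O(1)$ calls cover all lanes. ∎

Applied to $|\bar+\rangle$ words, this factory delivers $k^3$ encoded CCZ ancillae every $O(1)$ steps from $O(k^3)$ qubits. Its area per unit of bandwidth does not depend on the target error.

## 5 Architectural Trade-offs

### 5.1 Matching Supply to Demand

**Theorem 10.** *There is a constant $p_0>0$ with the following property. Every circuit of width $W$ and depth $D$ with at most $s$ shapes per layer can be simulated with $O(W+\lambda^3)$ qubits in $O(sD)$ steps. For $p<p_0$, the output is within $\varepsilon$ of the ideal distribution in total variation distance.*

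*Proof.* Pad the width to $W=kr$, and store qubit $jr+w$ in lane $j$ of word $w$, for $0\le w<r$. We pad incomplete banks with dummy words. Each operation below then takes $O(W+k^3)$ qubits and $O(1)$ steps.

**Hadamard on all lanes.** CCZ with an all-ones word gives CZ. Apply CZ between the data and a fresh $|\bar+\rangle$ word, read out the data in the $X$ basis, and correct with logical $X$ gates. This applies $H$, and hence also gives Toffoli.

**Swaps on chosen lanes.** Logical $X$ gates write any classical mask into a $|\bar0\rangle$ word. Three Toffolis controlled on the mask swap exactly the chosen lanes of two words.

**Cyclic shifts.** A shift by $ar+b$, with $0\le b<r$, moves word $w$ to $w+b \bmod r$. It rotates the lanes by $a$, or by $a+1$ if $w+b\ge r$. Corollary 5 handles each of the two classes of words.

To execute all gates of one shape, swap their first, second and third operands into three scratch registers initialized to zero. Shift these registers so that the operands align, and apply the gate in every lane. Then shift back and swap back. Unused scratch lanes never become entangled with the data and are discarded.

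A layer thus takes $O(s)$ steps. The whole simulation has $\mathrm{poly}(W,D,n)$ failure events, each of probability $e^{-\Omega(n)}$. Their total is at most $\varepsilon$ when the constant in the choice of $m$ is large enough. ∎

For example, $b$-bit addition with error $1/\mathrm{poly}(b)$ takes $O(b)$ noisy qubits and $O(\log b)$ steps. The guarantee of [5] at the same area is $O(\log^2 b)$ steps.

### 5.2 π/8 Gates and Arbitrary Wiring

**Corollary 11.** *With $S$ and $\pi/8$ gates allowed, Theorem 10 holds with $O(sD+\lambda^4)$ steps.*

*Proof.* We use reusable catalyst states, as in [21]. Give each data qubit $O(1)$ adjacent helpers, which preserves the bound on shapes up to a constant.

A controlled-$ZX$ onto $|{\pm i}\rangle$ applies $S^{\pm1}$ to its control and leaves the target unchanged. Start from $|0\rangle\propto|{+i}\rangle+|{-i}\rangle$, and apply this gate with fresh $|+\rangle$ controls in $O(\log W)$ doubling rounds. The result is proportional to $|{+i}\rangle^{\otimes W}+|{-i}\rangle^{\otimes W}$. Its two orthogonal branches run the intended circuit and its complex conjugate, which have the same output distribution.

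Next prepare $|\tau\rangle\propto|0\rangle+e^{i\pi/4}|1\rangle$ at every site to accuracy $\varepsilon/2W$. The Solovay–Kitaev theorem [22] does this in $O(\lambda^4)$ layers of Clifford and CCZ gates.

Since $SX|\tau\rangle=e^{i\pi/4}|\tau\rangle$, a controlled-$SX$ onto $|\tau\rangle$ applies the $\pi/8$ gate to its control. Controlled-$S$ consists of a Toffoli onto a helper, $S$ on that helper, and a second Toffoli. Apply Theorem 10 to the resulting circuit with error $\varepsilon/2$. ∎

**Corollary 12.** *Suppose the operands of each gate lie within distance $R\ge2$, with no limit on shapes. Then $O(W+\lambda^3)$ qubits and $O(D\log R)$ steps suffice. So do $O((W+\lambda^3)\log R)$ qubits and $O(D)$ steps. Taking $R=W$ covers arbitrary wiring.*

*Proof.* Take a power of two $R'$ with $2R\le R'<4R$. Partition the qubits into segments of length $R'$ in two ways, offset by $R'/2$. Every gate lies inside a segment of one partition.

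For each partition in turn, permute its segments so that the operands of each gate are consecutive. Apply the resulting $O(1)$ shapes, then permute back. A Beneš network [23] performs each permutation in $O(\log R)$ stages, and all swaps in a stage have the same offset. Theorem 10 gives the first bound.

For the second, apply each stage to its own register of Bell pairs, all in parallel. Teleport the data through this chain by simultaneous Bell measurements. The correction on each output depends on the $O(\log R)$ outcomes along its path, which takes one lookup. ∎

### 5.3 Latency and Area Compared

Table 1 lists the overheads for sufficiently wide circuits. Some such condition is needed, since constant overhead is impossible uniformly in $W$ and $D$ [24]. Ours is $W\ge\lambda^3$, while the additive area term in [5] is quasi-polynomial in $\lambda$.

| Scheme | Circuits | Area overhead | Time overhead |
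|---|---|---|---|
| Nguyen–Pattison [4] | all | $O(1)$ | $\lambda^{1+o(1)}$ |
| Nguyen–Pattison [4] | all | $\lambda^{1+o(1)}$ | $O(1)$ |
| Han–Liu [5] | all | $O(1)$ | $O(\lambda)$ |
| **Theorem 10** | $O(1)$ shapes per layer | $O(1)$ | $O(1)$ |
| Corollary 12 | all | $O(1)$ | $O(\log W)$ |
| Corollary 12 | all | $O(\log W)$ | $O(1)$ |

*Table 1: Overheads relative to the noiseless circuit.*

The comparison has three limits.

**Classical control.** References [4, 5] charge for the depth of classical processing, while we count a table lookup as constant time. Our controller fits the model of polynomial noiseless side computation used in [7, 13]. Faster control alone would not remove the logarithm from [4, 5], where it comes from serialized quantum gates and quantum loading circuits. We claim no improvement when classical gates of bounded fan-in are charged for their depth.

**Unstructured wiring.** For arbitrary circuits with $D/\varepsilon$ polynomial in $W$, Corollary 12 only matches the slowdown of [5].

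**Physical layout.** The constants and threshold are unoptimized, and qubit movement is free, as in [2–7]. The result is asymptotic and gives no better numbers for the 32-bit ion trap layouts of [1].

## 6 Conclusion

Running at the speed of data need not become more expensive per qubit as the required error falls. Given the codes of Facts 1 and 2, both QEC and CCZ gates can be supplied at constant area per unit of bandwidth. Sufficiently wide local and arithmetic circuits then run within constant factors of their noiseless width and depth.

The remaining logarithm comes from routing arbitrary permutations. Whether it can be removed, and whether shallow decoders can replace the lookup tables, are open questions.

## References

1. N. Isailovic, M. Whitney, Y. Patel, J. Kubiatowicz. Running a quantum circuit at the speed of data. ISCA 2008; arXiv:0804.4725.
2. D. Gottesman. Fault-tolerant quantum computation with constant overhead. arXiv:1310.2984.
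3. O. Fawzi, A. Grospellier, A. Leverrier. Constant overhead quantum fault-tolerance with quantum expander codes. FOCS 2018.
4. Q. T. Nguyen, C. A. Pattison. Quantum fault tolerance with constant-space and logarithmic-time overheads. STOC 2025; arXiv:2411.03632.
5. Z. Han, Z.-W. Liu. Purely-logarithmic-time- and constant-space-overhead fault-tolerant quantum computation. arXiv:2609.28461.
6. Q. Xu et al. Batched high-rate logical operations for quantum LDPC codes. arXiv:2510.06159.
7. L. Golowich, K. Chang, G. Zhu. Constant-overhead addressable gates via single-shot code switching. arXiv:2510.06760.
8. A. Wills, M.-H. Hsieh, H. Yamasaki. Constant-overhead magic state distillation. arXiv:2408.07764.
9. Y. Li, Z. Li, Z. Han, Z.-W. Liu. Parallelizable and addressable transversal non-Clifford gates on good quantum LDPC codes. arXiv:2609.26691.
10. G. Zhu, S. J. S. Tan, R. Kobayashi, P.-S. Hsin. Sipser-Spielman meets Dijkgraaf-Witten. arXiv:2609.31541.
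11. W. Gay, F. G. Jeronimo. Constant-query PCPs of length O(n log n) for Circuit-SAT via code-to-PCP holography. arXiv:2611.37771.
12. Good multiplicative locally testable codes from coset complexes over matrix algebras. arXiv:2612.16305.
13. L. Golowich, V. Guruswami. Constant-overhead injection into quantum codes. arXiv:2609.39345.
14. A. Kovalev, L. Pryadko. Fault tolerance of quantum low-density parity check codes with sublinear distance scaling. Phys. Rev. A 87, 2013.
15. E. Knill. Quantum computing with realistically noisy devices. Nature 434, 2005.
16. S. Bravyi, B. Terhal. A no-go theorem for a two-dimensional self-correcting quantum memory based on stabilizer codes. New J. Phys. 11, 2009.
17. T. Draper, S. Kutin, E. Rains, K. Svore. A logarithmic-depth quantum carry-lookahead adder. arXiv:quant-ph/0406142.
18. A. Fowler, S. Devitt, L. Hollenberg. Implementation of Shor's algorithm on a linear nearest neighbour qubit array. arXiv:quant-ph/0402196.
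19. A. Blumer, A. Ehrenfeucht, D. Haussler, M. Warmuth. Occam's razor. Inf. Process. Lett. 24, 1987.
20. B. Eastin. Distilling one-qubit magic states into Toffoli states. Phys. Rev. A 87, 2013.
21. C. Gidney, A. Fowler. Efficient magic state factories with a catalyzed CCZ to 2T transformation. Quantum 3, 2019.
22. C. Dawson, M. Nielsen. The Solovay–Kitaev algorithm. Quantum Inf. Comput. 6, 2006.
23. V. Beneš. *Mathematical Theory of Connecting Networks and Telephone Traffic.* Academic Press, 1965.
24. K. Bharti, T. Haug, A. Tanggara. Fault-tolerant quantum computation cannot be achieved with constant spacetime overhead. arXiv:2608.26272.
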